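\documentclass{amsart}
\usepackage{amssymb,mathtools,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\calR}{\mathcal R}
\newcommand{\calB}{\mathcal B}
\newcommand{\calL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Curvature Measures and Rigidity]{Curvature Measures and Rigidity for Harmonic Maps to NPC Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58E20; Secondary 53C43, 53C24}

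\begin{abstract}
Let $u$ be a harmonic map from a Riemannian manifold to an arbitrary NPC space. We prove that the linearized curvature tensor of the pullback metric of $u$ is a Radon measure whose singular part has nonpositive curvature operator. On the preimage of a smooth submanifold of the target, totally geodesic or not, the absolutely continuous part satisfies the classical Gauss equation. The Bochner method therefore needs no estimate on the singular set of $u$. We extend the rigidity theorems of Corlette and of Siu and Sampson to all NPC spaces that are countable unions of smooth submanifolds of nonpositive complex sectional curvature. These include Riemannian complexes with variable curvature and curved faces. In particular, the DM hypothesis can be removed from the rank one rigidity theorem in \cite{dmv}.
\end{abstract}

\maketitle

\section{Introduction}

Harmonic maps prove rigidity theorems through Bochner formulas. For smooth targets this is the method of Siu \cite{siu} and Sampson \cite{sam} on K\"ahler manifolds, and of Corlette \cite{cor}, Jost and Yau \cite{jy}, and Mok, Siu and Yeung \cite{msy} on locally symmetric spaces. Gromov and Schoen \cite{gs} constructed harmonic maps into nonpositively curved (NPC) Riemannian complexes. When the complex is $F$-connected, they showed that the singular set of the map has codimension at least two. This allowed them to integrate Corlette's formula across it and to prove $p$-adic superrigidity in rank one.

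The same plan has since been carried out for DM-complexes \cite{dm,dmv}, for the Weil--Petersson completion of Teichm\"uller space \cite{dmt}, and for non-locally finite Euclidean buildings \cite{bdm}; see the survey \cite{dms}. Each class of targets has required its own regularity theory. The singular set was shown to be rectifiable by Dees \cite{dees}, and its strata were treated by Breiner and Dees \cite{bd} and, for DM-complexes, by Stoner and Sun \cite{ss}. The plan does not extend to general complexes. A harmonic map that runs through the vertex of a cone of angle greater than $2\pi$ can already be singular along a hypersurface. For general NPC targets there are inequalities of Eells--Sampson type \cite{chen,fre,zzz}, but these give no rigidity when the domain is negatively curved.

The aim of this paper is to show that the singular set need not be controlled at all. Its contribution to the Bochner formulas can be nonzero, but it always has the favorable sign.

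Let $u:(M,g)\to Y$ be a harmonic map to an NPC space, and let $\pi$ be its pullback metric, a locally bounded measurable tensor. The \textbf{linearized curvature} $\calR\pi$ is the distribution with values in algebraic curvature tensors whose sectional form is
\begin{equation}\label{eq:defR}
\calR\pi(a,b)=\tfrac12\big[(\nabla^2_{a,b}+\nabla^2_{b,a})\pi(a,b)-\nabla^2_{a,a}\pi(b,b)-\nabla^2_{b,b}\pi(a,a)\big].
\end{equation}
The Bochner formulas of rigidity theory are contractions of $\calR\pi$ with parallel tensors. Our first result holds for every NPC target.

\begin{theorem}\label{thm:measure}
If $u:M\to Y$ is a harmonic map to an NPC space, then $\pi\in W^{1,1}_{\rm loc}$ and $\calR\pi$ is a Radon measure. Its singular part has the form
\[
\calR^s\pi=-\sum_{j}(\xi\wedge\eta_j)^2\,|\calR^s\pi|
\]
with covectors $\xi,\eta_j$ depending on the point. In particular, $\calR^s\pi$ has nonpositive curvature operator.
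\end{theorem}

The NPC condition is a condition on sectional curvature, whereas the formulas of Sampson and Corlette need a sign on the complex sectional curvature or on the curvature operator. By Theorem \ref{thm:measure}, the singular part has the strongest of these signs automatically. Our second result computes the absolutely continuous part $\calR^a\pi$.

\begin{definition}\label{def:piece}
A \textbf{smooth piece} of $Y$ is a Riemannian manifold $N$ with a map $\iota:N\to Y$ such that, locally on $N$,
\begin{equation}\label{eq:piece}
d_N(p,q)-C\,d_N^3(p,q)\le d(\iota p,\iota q)\le d_N(p,q).
\end{equation}
It is \textbf{totally geodesic} if one can take $C=0$. We call $Y$ \textbf{smoothly rectifiable} if each compact subset is covered by countably many smooth pieces. We say that it has $K_{\mathbb C}\le0$ if these pieces can be chosen with nonpositive complex sectional curvature.
\end{definition}

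Nothing is assumed about how the pieces fit together, and their dimensions may be unbounded. Every locally finite NPC Riemannian simplicial complex is smoothly rectifiable, with its open simplices as pieces (Lemma \ref{lem:complex}). So are DM-complexes and the Weil--Petersson completion, and the latter has $K_{\mathbb C}\le 0$ by \cite{wu}. The notation in the next statement is explained in Section \ref{sec:tensors}.

\begin{theorem}\label{thm:gauss}
Let $u:M\to Y$ be a harmonic map to an NPC space and let $\iota:N\to Y$ be a smooth piece. For almost every $x\in u^{-1}(\iota N)$ there is a germ of a smooth map $w:(M,x)\to N$ with $\iota w(x)=u(x)$ such that $A=\nabla dw(x)$ is trace-free and, at $x$,
\[
\pi=\pi_w,\qquad \nabla\pi=\nabla\pi_w,\qquad \calR^a\pi=A\wedge A+w^*R^N-R^M\!\cdot\pi .
\]
If the piece is totally geodesic, then also $d(u(y),\iota w(y))=o(d_M^2(x,y))$.
\end{theorem}

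These local theorems have the following global consequences.

\begin{theorem}\label{thm:rankone}
Let $X$ be a quaternionic hyperbolic space of quaternionic dimension at least two, or the Cayley hyperbolic plane. Let $\Gamma$ be a torsion-free discrete group of isometries of $X$, acting isometrically on a smoothly rectifiable NPC space $Y$ with $K_{\mathbb C}\le0$. If $u:X\to Y$ is an equivariant harmonic map with finite energy on $\Gamma\backslash X$, then $\pi=c^2g$ for a constant $c\ge0$. If the pieces are totally geodesic, then
\[
d(u(x),u(y))=c\,d_X(x,y)\qquad\text{for all }x,y\in X.
\]
\end{theorem}

We call a map on a complex manifold \textbf{pluriharmonic} if it is harmonic for every K\"ahler metric on every open subset. For smooth maps this is the usual notion.

\begin{theorem}\label{thm:kahler}
Let $(M,\omega)$ be a compact K\"ahler manifold whose fundamental group acts isometrically on a smoothly rectifiable NPC space $Y$ with $K_{\mathbb C}\le0$. Let $u:\widetilde M\to Y$ be an equivariant map of least energy. Then the $(1,1)$-form $T_u$ associated with the Hermitian part of $\pi$ is closed. If an equivariant map of least energy exists for every K\"ahler form cohomologous to $\omega$, then $u$ is pluriharmonic.
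\end{theorem}

The existence hypothesis holds, for instance, when $Y$ is locally compact and the action fixes no point at infinity \cite[Theorem 2.2.1]{ks2}. Apart from the last assertion of Theorem \ref{thm:kahler}, the proofs use only that $u(x)$ lies in a countable union of suitable pieces for almost every $x$. So in the earlier approach it would have been enough to know that the singular set has measure zero. The curvature hypothesis on the pieces cannot be dropped (Remark \ref{rem:sharp}).

There are two main difficulties. The first is that $u$ has no second derivatives from which $\calR\pi$ could be computed. We express $\calR\pi$ instead through the defects in the parallelogram law, which the harmonic map equation controls in $L^1$. Once $\calR\pi$ is known to be a measure, the Bianchi identity and the theorem of De Philippis and Rindler \cite{dpr} force its singular part to be determined by its Ricci trace. That trace has a sign. The second difficulty is that the preimage of a piece may be a nowhere dense set of positive measure, on which $u$ satisfies no classical equation. We show that near almost every point of this set, $u$ agrees to second order with smooth harmonic maps into the piece. The parallelogram identity shows that second order contact is enough to determine the curvature.

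Several ingredients come from earlier work. The two-point inequality of Section \ref{sec:par} refines the translation argument behind the Lipschitz estimate of Korevaar and Schoen \cite{ks1}. Lemma \ref{lem:proj} is a metric form of positive reach; compare \cite{lyt}. Averaging over the isotropy group to obtain a Bochner formula is the method of \cite{msy}. Sums of squares of decomposable $2$-forms were singled out by Petrunin \cite{pet}, and a measure-valued curvature tensor for limits of manifolds with a lower curvature bound was constructed in \cite{lp}.

\subsection{Outline of this paper}
\begin{itemize}
\item Section \ref{sec:prelim} fixes notation and states the results that we quote.
\item Section \ref{sec:par} bounds the defects in the parallelogram law.
\item Section \ref{sec:measure} constructs the curvature measure and proves Theorem \ref{thm:measure}.
\item Section \ref{sec:pieces} compares $u$ with harmonic maps into a smooth piece.
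\item Section \ref{sec:gauss} proves Theorem \ref{thm:gauss}.
\item Section \ref{sec:main} derives the Bochner inequality and proves Theorems \ref{thm:rankone} and \ref{thm:kahler}.
\item The Appendix shows that Riemannian complexes are smoothly rectifiable.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
We list the facts about NPC spaces, harmonic maps and measures that will be used. Throughout, $n=\dim M$.

\subsection{NPC spaces}
An \textbf{NPC space} is a complete geodesic space $(Y,d)$ in which
\begin{equation}\label{eq:npc}
d^2(p,(1-t)q+tr)\le(1-t)d^2(p,q)+t\,d^2(p,r)-t(1-t)d^2(q,r).
\end{equation}
Here $t\mapsto(1-t)q+tr$ is the geodesic from $q$ to $r$. The distance between two geodesics is a convex function. Any four points satisfy Reshetnyak's inequality \cite[Section 2.1]{ks1}
\begin{equation}\label{eq:quad}
d^2(p,q')+d^2(q,p')\le d^2(p,p')+d^2(q,q')+2\,d(p,q)\,d(p',q').
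\end{equation}

\subsection{Harmonic maps into NPC spaces}
A map $u:M\to Y$ is \textbf{harmonic} if it locally minimizes the Korevaar--Schoen energy $E$. Such a map is locally Lipschitz \cite[Theorem 2.4.6]{ks1}. By \cite[Sections 1.9 and 2.3]{ks1} there is a nonnegative symmetric tensor $\pi\in L^\infty_{\rm loc}$, the \textbf{pullback metric}, with $|\nabla u|^2=\tr\pi$. In coordinates, for each vector $a$ and almost every $x$,
\[
\pi_x(a,a)=\lim_{t\to0}t^{-2}d^2(u(x),u(x+ta)).
\]
Variations in the target and in the domain give, in the sense of distributions,
\begin{align}
\Delta d^2(u,p)&\ge2\tr\pi\qquad\text{for all }p\in Y,\label{eq:target}\\
\Div\pi&=\tfrac12\,d\tr\pi;\label{eq:domain}
\end{align}
see \cite[Section 2]{gs}, \cite[Theorem 2.3.2]{ks1} and \cite[Chapter 10]{ef}. If $u,w$ are any maps of finite energy and $0\le\eta\in C_c^\infty$, put $u_t=(1-t\eta)u+t\eta w$ and $w_t=(1-t\eta)w+t\eta u$. By \cite[Lemma 2.4.2]{ks1}, as $t\downarrow0$,
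\begin{equation}\label{eq:interp}
E(u_t)+E(w_t)\le E(u)+E(w)-t\int\langle\nabla\eta,\nabla d^2(u,w)\rangle+O(t^2).
\end{equation}

\subsection{Curvature tensors}\label{sec:tensors}
An algebraic curvature tensor $S$ is determined by its sectional form $S(a,b):=S(a,b,b,a)$. It has \textbf{nonpositive complex sectional curvature} if $S(Z,W,\bar W,\bar Z)\le0$ for all complex vectors $Z,W$. For covectors $\xi,\eta$ and a vector-valued symmetric form $A$, set
\begin{align*}
(\xi\wedge\eta)^2(a,b,c,d)&=(\xi\wedge\eta)(a,b)\,(\xi\wedge\eta)(d,c),\\
(A\wedge A)(a,b,c,d)&=\langle A(a,d),A(b,c)\rangle-\langle A(a,c),A(b,d)\rangle .
\end{align*}
Regard $\pi$ as an endomorphism, and let $R^M\!\cdot\pi$ be the average of the four tensors obtained by applying $\pi$ to one argument of $R^M$.

Let $w:M\to N$ be smooth, with pullback metric $\pi_w$ and Hessian $A=\nabla dw$. Then
\begin{align}
\nabla_c\pi_w(a,b)&=\langle A(c,a),dw(b)\rangle+\langle dw(a),A(c,b)\rangle,\label{eq:first}\\
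\calR\pi_w&=A\wedge A+w^*R^N-R^M\!\cdot\pi_w.\label{eq:smoothgauss}
\end{align}
To obtain \eqref{eq:smoothgauss}, differentiate \eqref{eq:first} and use the Ricci identity
\[
\nabla_aA(b,c)-\nabla_bA(a,c)=R^N(dw(a),dw(b))dw(c)-dw(R^M(a,b)c).
\]

\subsection{Measures satisfying a differential constraint}
We use the following case of the main theorem of \cite{dpr}.

\begin{theorem}[Theorem 1.1 in \cite{dpr}]\label{thm:dpr}
Let $\nu$ be a finite vector-valued Radon measure on an open subset of $\RR^n$ with $\sum_lA_l\partial_l\nu=0$, where the $A_l$ are constant matrices. Then for $|\nu|^s$-almost every $x$ there is $\xi\ne0$ with $\sum_l\xi_lA_l\frac{d\nu}{d|\nu|}(x)=0$.
\end{theorem}

\section{Parallelogram estimates}\label{sec:par}
In this section we show that, on average, a harmonic map satisfies the parallelogram law to fourth order. In Sections \ref{sec:par}--\ref{sec:gauss} we work in a coordinate ball $U\subset\RR^n$ on which $u$ is Lipschitz. We fix an open set $V\Subset U$. Constants may depend on $u$, $g$ and $V$, and all scales are small. Put
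\[
F(x,y)=d^2(u(x),u(y)),\qquad\text{so that}\qquad F(x,y)\le C|x-y|^2 .
\]

For $a,b\in\RR^n$, inequality \eqref{eq:quad} gives
\[
F(x+ta,y)+F(x,y+tb)\le F(x,y)+F(x+ta,y+tb)+F(x,x+ta)+F(y,y+tb).
\]
Dividing by $t^2$ and letting $t\to0$, we find that
\[
\mu(a,b):=\partial^x_a\partial^y_bF+\pi_x(a,a)+\pi_y(b,b)\ge0
\]
as a distribution on $U\times U$. Thus $\mu$ is a nonnegative quadratic form on $\RR^n\oplus\RR^n$ whose coefficients are Radon measures. It can be evaluated on continuous vector fields.

Choose a smooth orthonormal frame $e_1,\dots,e_n$ on $U$ and write $\Delta=\sum_{i\ge1}e_i^2+e_0$, where $e_0$ is a vector field. On $U\times U$ put $X_i=(e_i(x),e_i(y))$ and
\[
L=\sum_{i\ge1}X_i^2+X_0=\Delta_x+\Delta_y+2\sum_{i\ge1}e_i^xe_i^y .
\]
By \eqref{eq:target}, applied in each variable,
\begin{equation}\label{eq:LF}
LF\ge2\sum_{i\ge1}\mu(X_i)\ge0 .
\end{equation}

\begin{lemma}\label{lem:mu}
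The measure $\mu(b,b)$ gives mass at most $C|b|^2h^{n+2}$ to the set $\{x\in V,\ |x-y|\le h\}$.
\end{lemma}
\begin{proof}
Test \eqref{eq:LF} with $\varphi=\chi(x)\zeta((y-x)/h)$, where $\chi,\zeta\ge0$ are smooth cutoff functions equal to $1$ on $V$ and on the unit ball. The fields $X_i$ are tangent to the diagonal, so $X_i(y-x)$ and $X_i^2(y-x)$ are $O(|y-x|)$. Hence $|L^*\varphi|\le C$ independently of $h$, and
\[
\sum_{i\ge1}\int\varphi\,\mu(X_i)\le C\int_{\operatorname{supp}\varphi}F\le Ch^{n+2}.
\]
We can write $(b,b)=\sum_{i\ge1}c_iX_i+(0,b')$ with $|c_i|\le C|b|$ and $|b'|\le C|b||x-y|$. Since $\mu\ge0$ and $\mu(0,b')=\pi_y(b',b')$, we have
\[
\mu(b,b)\le C|b|^2\Big(\sum_{i\ge1}\mu(X_i)+|x-y|^2\Big).
\]
The lemma follows.
\end{proof}

For a segment $[x,x+b]$ define
\[
\Phi(x,b)=\int_0^1\pi_{x+tb}(b,b)\,dt,\qquad \beta(x,b)=\Phi(x,b)-F(x,x+b).
\]
For each $b$ and almost every $x$, the number $\Phi(x,b)$ is the energy of the curve $t\mapsto u(x+tb)$. So $\beta\ge0$. Also $\Phi(x,b)\ge2F(x,x+\frac b2)+2F(x+\frac b2,x+b)$, and \eqref{eq:npc} gives
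\begin{equation}\label{eq:mid}
d^2\big(u(x+\tfrac b2),\ \tfrac12u(x)+\tfrac12u(x+b)\big)\le\tfrac14\beta(x,b).
\end{equation}
Consider the parallelogram with vertices $x$, $x+a$, $x+a+b$, $x+b$. For a function $G$ of segments, let $\Lambda[G](x;a,b)$ be the sum of $G$ over the four sides minus its sum over the two diagonals. By \eqref{eq:quad}, $\Lambda[F]\ge0$.

\begin{proposition}\label{prop:par}
For $|b|\le h$,
\[
\int_V\beta(x,b)\,dx\le C|b|^4,\qquad\int_V\fint_{|a|\le h}\Lambda[F](x;a,b)\,da\,dx\le Ch^4 .
\]
\end{proposition}
\begin{proof}
For fixed $b$ we have, as distributions in $(x,a)$,
\[
\Lambda[F](x;a,b)+\beta(x,b)+\beta(x+a,b)=\int_0^1\!\!\int_0^1\mu(b,b)(x+sb,\,x+a+tb)\,ds\,dt .
\]
The three terms on the left are nonnegative. Integrate over $x\in V$, average over $|a|\le h$, and apply Lemma \ref{lem:mu} on a slightly larger set. Each term contributes at most $C|b|^2h^2$. This gives the second estimate, and the choice $h=|b|$ gives the first.
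\end{proof}

\section{The curvature measure}\label{sec:measure}
We now turn the estimates of Section \ref{sec:par} into a bound on the linearized curvature, and then determine its singular part. Let $\calR_0\pi$ be defined by \eqref{eq:defR} with coordinate derivatives in place of covariant derivatives. Its components are
\begin{equation}\label{eq:comp}
(\calR_0\pi)_{ijkl}=\tfrac12(\partial_i\partial_k\pi_{jl}+\partial_j\partial_l\pi_{ik}-\partial_i\partial_l\pi_{jk}-\partial_j\partial_k\pi_{il}).
\end{equation}
Let $\psi(s,t)=(1-2\max\{|s-\frac12|,|t-\frac12|\})_+$. Its graph is the pyramid of height one over the unit square, and $\int\psi=\frac13$. The next lemma is Maxwell's correspondence between polyhedral surfaces and self-stressed frames, in the case of a square with its diagonals.

\begin{lemma}\label{lem:pyramid}
For all $a,b$ we have, as distributions in $x$,
\[
\Lambda[\Phi](x;a,b)=-\int_0^1\!\!\int_0^1\psi(s,t)\,\calR_0\pi(a,b)(x+sa+tb)\,ds\,dt .
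\]
\end{lemma}
\begin{proof}
Both sides are linear in $\pi$ and commute with mollification, so we may assume that $\pi$ is smooth. Pull $\pi$ back by $(s,t)\mapsto x+sa+tb$. The right side becomes
\[
\tfrac12\int(\psi_{tt}\pi_{ss}+\psi_{ss}\pi_{tt}-2\psi_{st}\pi_{st}),
\]
where the subscripts on $\psi$ are distributional derivatives. A crease of $\psi$ with unit tangent $\tau$, across which the normal derivative jumps by $\lambda$, contributes $\frac\lambda2\int\pi(\tau,\tau)\,d\mathcal H^1$. We have $\lambda=2$ on the sides and $\lambda=-2\sqrt2$ on the diagonals. These contributions add up to $\Lambda[\Phi]$.
\end{proof}

\begin{lemma}\label{lem:lap}
We have $\pi\in W^{1,1}_{\rm loc}$. The rough Laplacian $\Delta\pi$ is a Radon measure whose singular part is nonnegative definite.
\end{lemma}
\begin{proof}
Substitute $y=x+ha$ in \eqref{eq:LF}. As $h\to0$, the functions $h^{-2}F(x,x+ha)$ converge almost everywhere and locally boundedly to $\pi_x(a,a)$. In the variables $(x,a)$,
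\[
X_i=e_i(x)\cdot\partial_x+\frac{e_i(x+ha)-e_i(x)}{h}\cdot\partial_a\ \longrightarrow\ e_i(x)\cdot\partial_x+(De_i(x)a)\cdot\partial_a
\]
smoothly. The limit field acts on the function $\pi_x(a,a)$ as the Lie derivative $\calL_{e_i}$ acts on $\pi$. Hence $\Xi=\sum_{i\ge1}\calL_{e_i}^2\pi+\calL_{e_0}\pi$ satisfies $\Xi(a,a)\ge0$ for all $a$. It is therefore a nonnegative definite matrix of Radon measures.

The difference $\Xi-g^{kl}\partial_k\partial_l\pi$ is a first order operator with smooth coefficients applied to $\pi\in L^\infty$. Measures lie in $W^{-1,p}_{\rm loc}$ for $p>1$ close to $1$, so elliptic regularity gives $\pi\in W^{1,p}_{\rm loc}$. It follows that $\Delta\pi-\Xi\in L^1_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Since $\Lambda[\Phi]=\Lambda[F]+\Lambda[\beta]$, Proposition \ref{prop:par} gives
\[
\int_{|a|,|b|\le1}\big\|h^{-4}\Lambda[\Phi](\,\cdot\,;ha,hb)\big\|_{L^1(V)}\,da\,db\le C .
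\]
By Fatou's lemma, for almost every $(a,b)$ the norms are bounded along some sequence $h\to0$. By Lemma \ref{lem:pyramid}, the functions converge to $-\frac13\calR_0\pi(a,b)$ as distributions. So $\calR_0\pi(a,b)$ is a finite measure on $V$ for almost every $(a,b)$. Every component of $\calR_0\pi$ is a linear combination of finitely many of these. By Lemma \ref{lem:lap}, $\calR\pi-\calR_0\pi\in L^1_{\rm loc}$. Hence $\calR\pi$ is a measure with the same singular part as $\calR_0\pi$.

Take the trace of \eqref{eq:defR}, commute derivatives, and use \eqref{eq:domain}. Modulo $L^\infty_{\rm loc}$,
\[
\Ric(\calR\pi)(a,a)=\nabla_a(\Div\pi)(a)-\tfrac12\nabla^2_{a,a}\tr\pi-\tfrac12\Delta\pi(a,a)=-\tfrac12\Delta\pi(a,a).
\]
Write $\calR^s\pi=S\,|\calR^s\pi|$. By Lemma \ref{lem:lap}, $\Ric(S)\le0$ at $|\calR^s\pi|$-almost every point.

By \eqref{eq:comp}, the $2$-form $(\calR_0\pi)_{\cdot\,\cdot\,kl}$ is closed for all $k,l$. At $|\calR^s\pi|$-almost every point, Theorem \ref{thm:dpr} therefore gives a covector $\xi\ne0$ with $\xi\wedge S(\cdot,\cdot,c,d)=0$ for all $c,d$. Thus $S(a,b,c,d)=0$ whenever $a,b\in\ker\xi$, and by symmetry also whenever $c,d\in\ker\xi$. Normalize $|\xi|=1$ and identify vectors with covectors by $g$. Then $S$ is determined by the quadratic form $a\mapsto S(\xi,a,a,\xi)$ on $\xi^\perp$. Diagonalizing this form gives
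\[
S=\sum_j\lambda_j(\xi\wedge\eta_j)^2
\]
for an orthonormal basis $\{\eta_j\}$ of $\xi^\perp$. Here $\lambda_j=\Ric(S)(\eta_j,\eta_j)\le0$. Rescaling the $\eta_j$ finishes the proof.
\end{proof}

\begin{remark}
The singular part need not vanish. The identity map from the Euclidean plane to the NPC surface $(\RR^2,e^{2|x_1|}|dx|^2)$ is conformal and harmonic. For this map, $\calR^s\pi(\partial_1,\partial_2)$ is $-2$ times length measure on the line $x_1=0$.
\end{remark}

\section{Comparison with maps into a smooth piece}\label{sec:pieces}
In this section we approximate $u$ to second order at almost every point that it sends into a smooth piece. A piece is a countable union of small balls. So we fix a small closed strongly convex ball $\calB\subset N$, contained in a coordinate chart, on which \eqref{eq:piece} holds and $d\ge\frac12d_N$. We identify $\calB$ with its image in $Y$ and put
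\[
\delta=\dist(\cdot,\calB),\qquad \Omega=V\cap u^{-1}(\calB^\circ),
\]
where $\calB^\circ$ is the interior of $\calB$ in $N$.

\begin{lemma}\label{lem:proj}
There are constants $C,\delta_0>0$ with the following properties.
\begin{enumerate}
\item If $\sigma:[0,1]\to\calB$ is the geodesic of $N$ from $p$ to $q$, then $d(\sigma(t),(1-t)p+tq)\le Ct\,d^2(p,q)$.
\item Each $p\in Y$ with $\delta(p)<\delta_0$ has a unique nearest point $Pp\in\calB$, and
\[
d(Pp,Pq)\le\big(1+C\delta(p)+C\delta(q)\big)\,d(p,q).
\]
\end{enumerate}
If the piece is totally geodesic, one can take $C=0$.
\end{lemma}
\begin{proof}
(1) Let $\ell$ be the length of $\sigma$, and let $f(t)$ be the distance to be estimated. By \eqref{eq:npc} and \eqref{eq:piece}, the point $\sigma(t)$ is within $C\ell^2s^2$ of the midpoint in $Y$ of $\sigma(t-s)$ and $\sigma(t+s)$. Convexity of the distance gives
\[
f(t)\le\tfrac12f(t-s)+\tfrac12f(t+s)+C\ell^2s^2 .
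\]
So $f+C\ell^2t^2$ is convex. Since $f(0)=f(1)=0$, we get $f(t)\le C\ell^2t(1-t)$.

(2) Let $p'$ be a nearest point to $p$, let $z\in\calB$, and put $z_t=(1-t)p'+tz$. By (1), $d(p,z_t)\ge\delta(p)-Ct\,d^2(p',z)$. Insert this in \eqref{eq:npc} and let $t\to0$. We obtain
\[
d^2(p,z)\ge\delta^2(p)+(1-C\delta(p))\,d^2(p',z).
\]
Take $z=q'$, a nearest point to $q$, and add the same inequality with $p$ and $q$ exchanged. By \eqref{eq:quad},
\[
\big(2-C\delta(p)-C\delta(q)\big)\,d^2(p',q')\le2\,d(p,q)\,d(p',q').
\]
This gives the estimate, and the case $p=q$ gives uniqueness.
\end{proof}

Fix $x_0\in\Omega$ and put $p_0=u(x_0)$. Write $B_r$ for the coordinate ball of radius $r$ about $x_0$, and set
\[
\omega(r)=\sup_{B_r}\delta(u)\le Cr .
\]
For small $r$, let $w_r:B_r\to\calB$ minimize energy among maps into a small fixed ball about $p_0$ with the boundary values of $Pu$. By \cite{hkw}, $w_r$ is a smooth harmonic map into $N$ and is continuous up to the boundary. We have $\Delta d_N^2(w_r,p_0)\ge|\nabla w_r|^2$, so $d_N(w_r,p_0)\le Cr$ by the maximum principle.

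\begin{lemma}\label{lem:compare}
Let $H_r$ be the harmonic function on $B_r$ with boundary values $\delta^2(u)$. For small $r$,
\[
d^2(u,w_r)\le H_r+Cr^2\omega(r)\qquad\text{on }B_r .
\]
If the piece is totally geodesic, one can take $C=0$.
\end{lemma}
\begin{proof}
Write $w=w_r$ and $f=d^2(u,w)$, and let $u_t,w_t$ be as in \eqref{eq:interp}. We have $d(w,Pu)\le2\,d(w,u)$. So convexity of the distance and Lemma \ref{lem:proj}(1) give
\[
\delta(w_t)\le t\eta\,\delta(u)+\delta\big((1-t\eta)w+t\eta Pu\big)\le Ct\eta\,(\delta(u)+f).
\]
By \eqref{eq:piece}, a map into $\calB$ has the same energy for $d$ as for $d_N$. The minimality of $w$ and Lemma \ref{lem:proj}(2) therefore give
\[
E(w)\le E(Pw_t)\le E(w_t)+Ct\int\eta\,(\delta(u)+f)\,|\nabla w|^2+O(t^2).
\]
Also $E(u)\le E(u_t)$. Combining these with \eqref{eq:interp}, we get
\[
\Delta f\ge-C\kappa|\nabla w|^2,\qquad\text{where }\kappa=\omega(r)+\sup_{B_r}f .
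\]
So $f+C\kappa\,d_N^2(w,p_0)$ is subharmonic. Since $f=\delta^2(u)$ on $\partial B_r$, it follows that $f\le H_r+Cr^2\kappa$. As $H_r\le\omega(r)^2$, for small $r$ this implies $\kappa\le C\omega(r)$, and the lemma follows. In the totally geodesic case $E(Pw_t)\le E(w_t)$, so $f$ itself is subharmonic.
\end{proof}

\begin{lemma}\label{lem:contact}
For almost every $x_0\in\Omega$ we have $\sup_{B_r}d(u,w_r)=o(r^2)$. If the piece is totally geodesic, this supremum is $O(r^3)$.
\end{lemma}
\begin{proof}
Let $x_0$ be a density point of $\Omega$, so that $\theta(r)=|B_r\setminus\Omega|/|B_r|\to0$. Choose $s\in(r/2,r)$ such that the proportion of $\partial B_s$ outside $\Omega$ is at most $C\theta(r)$. The Poisson kernel bound gives $H_s\le C\theta(r)\omega(r)^2$ on $B_{r/4}$. Since $\delta(u)\le d(u,w_s)$, Lemma \ref{lem:compare} yields
\begin{equation}\label{eq:growth}
\omega(r/4)^2\le C\theta(r)\,\omega(r)^2+Cr^2\omega(r).
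\end{equation}
For small $r$, the ratio $\alpha(r)=\omega(r)/r^2$ therefore satisfies $\alpha(r/4)^2\le\frac12\alpha(r)^2+C$. Hence $\omega(r)=O(r^2)$.

It follows that almost all of $\Omega$ is covered by the sets
\[
\Omega_k=\{x\in\Omega:\ \delta(u(y))\le k|y-x|^2\text{ whenever }|y-x|<1/k\}.
\]
If $x_0$ is a density point of $\Omega_k$, then $\delta(u(y))\le k\dist(y,\Omega_k)^2=o(|y-x_0|^2)$. So $\omega(r)=o(r^2)$ for almost every $x_0$, and Lemma \ref{lem:compare} gives $d^2(u,w_r)=o(r^4)$.

In the totally geodesic case the last term of \eqref{eq:growth} is absent. Then $\omega(r)=O(r^3)$ at each density point, and $d(u,w_r)\le\omega(r)$.
\end{proof}

Let $v_r$ be the second order Taylor polynomial of $w_r$ at $x_0$, in the fixed coordinates on $U$ and $\calB$. It has the same $2$-jet as $w_r$, so $\nabla dv_r(x_0)$ is trace-free. From now on $r$ runs through the powers of $\frac12$.

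\begin{corollary}\label{cor:taylor}
For almost every $x_0\in\Omega$, the $1$-jets of $v_r$ at $x_0$ converge as $r\to0$, and
\begin{equation}\label{eq:taylor}
\sup_{B_{r/8}}d(u,v_r)=o(r^2).
\end{equation}
If the piece is totally geodesic, the $v_r$ converge to a quadratic polynomial $w$, and $d(u(y),w(y))=o(|y-x_0|^2)$.
\end{corollary}
\begin{proof}
The interior estimates for harmonic maps into a small ball \cite{gh} give $|D^kw_r|\le C_kr^{1-k}$ on $B_{r/2}$ for $k\ge1$. So $w_r-w_{r/2}$ solves a homogeneous linear elliptic system on $B_{r/4}$ whose coefficients are uniformly smooth after rescaling. By Lemma \ref{lem:contact} and the Schauder estimates,
\[
|D^k(w_r-w_{r/2})|=o(r^{2-k})\qquad\text{on }B_{r/8},\quad 0\le k\le3 .
\]
Summing over scales shows that the $1$-jets converge and that $|D^3w_r|=o(1/r)$ on $B_{r/8}$. This gives \eqref{eq:taylor}. In the totally geodesic case the differences are $O(r^{3-k})$. Then the $v_r$ converge to a polynomial $w$, and $|v_r-w|=O(r^3)$ on $B_r$.
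\end{proof}

\section{The Gauss equation}\label{sec:gauss}
Contact of order $o(r^2)$ determines squared distances in $B_r$ only up to $o(r^3)$, while curvature appears at order $r^4$. The missing order is recovered from the fact that the parallelogram, with its sides and diagonals weighted by opposite signs, is in equilibrium.

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
It suffices to treat almost every $x_0\in\Omega$.

\emph{Step 1: Choice of the point and the scales.} With $J$ running through $1,2,4,\dots$, put
\[
\Theta_r(x_0)=\sum_J\frac1J\Big(\frac Jr\Big)^4\fint_{B_r(x_0)}\fint_{|b|\le r/J}\beta(x,b)\,db\,dx .
\]
By Proposition \ref{prop:par}, $\int_V\Theta_r\le C$. By Fatou's lemma, almost every $x_0$ has a sequence of scales $r\to0$ along which
\begin{equation}\label{eq:goodscale}
\fint_{B_r}\fint_{|b|\le r/J}\beta(x,b)\,db\,dx\le CJ^{-3}r^4\qquad\text{for all }J .
\end{equation}
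Here $C$ depends on $x_0$. All limits below are taken along this sequence. We also require that $x_0$ is a density point of $\Omega$, that Corollary \ref{cor:taylor} holds there, and that
\begin{equation}\label{eq:lebesgue}
|\calR_0\pi-S_0\,dx|(B_r)=o(r^n),\qquad\fint_{B_r}|\pi-\pi(x_0)-\partial_{x-x_0}\pi(x_0)|\,dx=o(r),
\end{equation}
where $S_0$ is the density of $\calR_0\pi$ at $x_0$. By Theorem \ref{thm:measure}, these conditions hold almost everywhere.

We regard $(x,a,b)$ as uniformly distributed over $|x-x_0|,|a|,|b|\le r/100$. Means and probabilities refer to this distribution. The parallelogram then lies in $B_{r/8}$.

\emph{Step 2: The map $w$.} For two points of $\calB$ at distance $O(r)$, the midpoint in $Y$, the midpoint in $N$ and the coordinate midpoint agree up to $O(r^2)$, by Lemma \ref{lem:proj}(1). So \eqref{eq:mid} and \eqref{eq:taylor} give
\[
|D^2v_r(b,b)|^2\le C\beta(x,b)+Cr^4 .
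\]
By \eqref{eq:goodscale} with $J=1$, the second derivatives $D^2v_r$ are bounded. After passing to a subsequence, the $v_r$ converge to a quadratic polynomial $w$. We have $w(x_0)=u(x_0)$, and $\nabla dw(x_0)$ is trace-free. In the totally geodesic case, $w$ is the polynomial in Corollary \ref{cor:taylor}, which proves the last assertion of the theorem.

Let $\pi_r$ be the pullback metric of $v_r$, let $\Phi_r$ be formed from $\pi_r$ as $\Phi$ is from $\pi$, and put $F_r(x,y)=d_N^2(v_r(x),v_r(y))$. The $v_r$ are uniformly smooth, so
\begin{equation}\label{eq:smoothbend}
\Phi_r(x,b)=F_r(x,x+b)+O(|b|^4).
\end{equation}

\emph{Step 3: First derivatives.} By \eqref{eq:taylor} and \eqref{eq:piece}, $F-F_r=o(r^3)$ on $B_{r/8}\times B_{r/8}$. By \eqref{eq:goodscale} and \eqref{eq:smoothbend}, the mean of $|\Phi-\Phi_r|(x,b)$ is then $o(r^3)$. By \eqref{eq:lebesgue}, the same holds for the polynomial
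\[
(\pi-\pi_r)(x_0)(b,b)+\partial_{x-x_0+b/2}(\pi-\pi_r)(x_0)(b,b).
\]
Comparing coefficients and letting $r\to0$, we find that $\pi=\pi_w$ and $\partial\pi=\partial\pi_w$ at $x_0$.

\emph{Step 4: Curvature.} Fix $J$. Divide each side and each diagonal of the parallelogram into $J$ equal segments, and call their endpoints nodes. For a function $G$ of segments, put
\[
\Lambda_J[G]=J\sum\pm\,G(\text{segment}),
\]
where the sum is over the $6J$ small segments, with sign $+$ on the sides and $-$ on the diagonals. Then $\Lambda_J[\Phi]=\Lambda[\Phi]$ and $\Lambda_J[\Phi_r]=\Lambda[\Phi_r]$. By \eqref{eq:goodscale} and \eqref{eq:smoothbend},
\begin{equation}\label{eq:subdiv}
\operatorname{mean}\big|\Lambda[\Phi]-\Lambda_J[F]\big|\le Cr^4/J,\qquad\big|\Lambda[\Phi_r]-\Lambda_J[F_r]\big|\le Cr^4/J^2 .
\end{equation}

For points $z_y\in\calB$ indexed by the nodes $y$, consider the smooth function
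\[
\mathcal G(z)=J\sum\pm\,d_N^2(z_y,z_{y'}),
\]
summed over the small segments $[y,y']$. Then $\Lambda_J[F_r]=\mathcal G(v_r)$. With probability tending to $1$, all nodes lie in $\Omega$. In that event, \eqref{eq:piece} gives
\[
|\Lambda_J[F]-\mathcal G(u)|\le Cr^4/J^2 .
\]
At each node $y$, the sum $\sum\pm(y'-y)$ over the adjacent nodes $y'$ vanishes. This is clear at an interior node, and at the vertex $x$ it is the identity $a+b-(a+b)=0$. The other vertices are alike. Hence the gradient of $\mathcal G$ in the variable $z_y$, at the configuration $v_r$, is
\[
-2J\sum\pm\exp_{v_r(y)}^{-1}v_r(y')=-2J\,dv_r\Big(\sum\pm(y'-y)\Big)+O(r^2)=O(r^2).
\]
By \eqref{eq:taylor}, $\mathcal G(u)-\mathcal G(v_r)=o(r^4)$ for fixed $J$. Together with \eqref{eq:subdiv}, this shows that outside an event of probability $o(1)$, the mean of $r^{-4}|\Lambda[\Phi]-\Lambda[\Phi_r]|$ is at most $C/J+o(1)$.

On the other hand, Lemma \ref{lem:pyramid} and \eqref{eq:lebesgue} give
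\begin{align*}
\operatorname{mean}\big|\Lambda[\Phi]+\tfrac13S_0(a,b)\big|&=o(r^4),\\
\sup\big|\Lambda[\Phi_r]+\tfrac13\calR_0\pi_w(x_0)(a,b)\big|&=o(r^4).
\end{align*}
Therefore $|S_0-\calR_0\pi_w(x_0)|\le C/J$. As $J$ is arbitrary, $S_0=\calR_0\pi_w(x_0)$. The difference $\calR\pi-\calR_0\pi$ is a pointwise expression in $\pi$ and $\partial\pi$. So Step 3 gives $\calR^a\pi=\calR\pi_w$ at $x_0$, and \eqref{eq:smoothgauss} completes the proof.
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{Local Results}
Theorems \ref{thm:measure} and \ref{thm:gauss} combine into a single Bochner inequality. Call a linear functional $Q$ on algebraic curvature tensors \textbf{admissible} if it is a sum or an average of functionals $S\mapsto S(Z,W,\bar W,\bar Z)$.

\begin{theorem}\label{thm:bochner}
Let $u:M\to Y$ be a harmonic map to an NPC space. Suppose that, for almost every $x$, the point $u(x)$ lies in a fixed countable union of smooth pieces of nonpositive complex sectional curvature. Let $Q$ be a continuous field of admissible functionals. Then $Q(\calR^s\pi)\le0$. At almost every point, with $A$ as in Theorem \ref{thm:gauss},
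\[
Q(\calR^a\pi)\le Q(A\wedge A)-Q(R^M\!\cdot\pi).
\]
\end{theorem}
\begin{proof}
We have $(\xi\wedge\eta)^2(Z,W,\bar W,\bar Z)=|(\xi\wedge\eta)(Z,W)|^2\ge0$ and $Q(w^*R^N)\le0$. Now apply Theorems \ref{thm:measure} and \ref{thm:gauss}.
\end{proof}

We will use the identity
\begin{equation}\label{eq:AA}
(A\wedge A)(Z,W,\bar W,\bar Z)=\langle A(Z,\bar Z),A(W,\bar W)\rangle-|A(Z,\bar W)|^2 .
\end{equation}
The following lemma goes back to \cite{msy}. We include a short proof of the form that we need.

\begin{lemma}\label{lem:Q}
Let $X$ be as in Theorem \ref{thm:rankone}. There is a parallel admissible $Q$ on $X$, invariant under isometries, such that $Q(R^X\!\cdot\pi)=0$ for all symmetric $\pi$, and $Q(A\wedge A)<0$ for all trace-free $A\ne0$.
\end{lemma}
\begin{proof}
Let $K$ be the isotropy group of a point, so that $K=Sp(m)Sp(1)$ or $Spin(9)$. The tangent space contains a subspace $\HH^2$ tangent to a totally geodesic quaternionic hyperbolic plane. A subgroup of $K$ acts on it as $Sp(2)Sp(1)$. Put $e=(1,0)$ and $e'=(0,1)$, and set
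\[
Z=e-\sqrt{-1}\,e\mathbf i,\qquad W=e'-\sqrt{-1}\,e'\mathbf i,\qquad Q(S)=\int_KS(kZ,kW,k\bar W,k\bar Z)\,dk .
\]
Then $Q$ is $K$-invariant, so it extends to an invariant parallel field. The vectors $Z,W$ have type $(1,0)$ in a totally geodesic complex hyperbolic plane, so $Q(R^X)=0$. By invariance, $Q(R^X\!\cdot\pi)$ is a multiple of $\tr\pi$. Taking $\pi=g$ shows that the multiple is zero.

Let $\ell$ be the quaternionic or Cayley line through $e$, of real dimension $s$. The stabilizer of $e$ and $e\mathbf i$ contains $Sp(m-1)$ or $SU(4)$, respectively, and is transitive on the unit sphere of $\ell^\perp$. The stabilizer of $\ell$ is transitive on the unit sphere of $\ell$. Average over these two groups in turn. For trace-free $A$, the first term of \eqref{eq:AA} averages to
\[
\frac{4}{s(n-s)}\langle\tr_\ell A,\tr_{\ell^\perp}A\rangle=-\frac{4}{s(n-s)}|\tr_\ell A|^2\le0 .
\]
The same holds for each $k^*A$. Hence $Q(A\wedge A)\le-\int_K|A(kZ,k\bar W)|^2dk$.

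Suppose that this integral vanishes. Taking real parts, $B(e,e')+B(e\mathbf i,e'\mathbf i)=0$ for every $B=k^*A$. The frames $(e,e\mathbf j,e',e'\mathbf j)$ and $(e\mathbf i,e\mathbf j,e'\mathbf i,e'\mathbf j)$ lie in the $K$-orbit of $(e,e\mathbf i,e',e'\mathbf i)$. So any two of $B(e,e')$, $B(e\mathbf i,e'\mathbf i)$ and $B(e\mathbf j,e'\mathbf j)$ have sum zero, and all three vanish. Thus $A$ vanishes on the $K$-orbit of the pair $(e,e')$. This orbit contains all pairs of unit vectors $v\in\ell$, $v'\in\ell^\perp$, and with each such pair it contains $((v+v')/\sqrt2,(v-v')/\sqrt2)$. So $A(v,v')=0$ and $A(v,v)=A(v',v')$ for all such pairs. Hence $A$ is a multiple of $g$, and being trace-free it is zero.
\end{proof}

\subsection{Proofs of the Rigidity Theorems}

\begin{proof}[Proof of Theorem \ref{thm:rankone}]
Let $Q$ be as in Lemma \ref{lem:Q}. By Theorem \ref{thm:bochner}, $Q(\calR\pi)$ is a nonpositive measure on $M=\Gamma\backslash X$. Since $Q$ is parallel, integration by parts gives
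\[
\Big|\int_M\chi\,Q(\calR\pi)\Big|\le C\int_M|\nabla^2\chi|\tr\pi\qquad\text{for }\chi\in C_c^\infty(M).
\]
Convolving Lipschitz cutoff functions with a fixed radial kernel on $X$ gives functions $\chi\ge0$ with uniformly bounded Hessians that equal $1$ on an exhaustion of $M$. The energy is finite, so $Q(\calR\pi)=0$. By Theorem \ref{thm:bochner} and Lemma \ref{lem:Q}, $A=0$ almost everywhere. By Theorem \ref{thm:gauss} and \eqref{eq:first}, $\nabla\pi=0$ almost everywhere. Since $\pi\in W^{1,1}_{\rm loc}$, it is parallel. So $\pi=c^2g$, and $u$ is $c$-Lipschitz.

Now let the pieces be totally geodesic. For $(x,v)\in TX$ put $x_\pm=\exp_x(\pm hv)$ and
\[
m_h(x,v)=h^{-2}\,d\big(u(x),\ \tfrac12u(x_-)+\tfrac12u(x_+)\big).
\]
Since $A=0$, the last assertion of Theorem \ref{thm:gauss} shows that, for almost every $x$ and all $v$,
\[
m_h\to0,\qquad h^{-2}d^2(u(x_-),u(x_+))\to4c^2|v|^2\qquad\text{as }h\to0 .
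\]
In a chart, $x$ is within $Ch^2$ of the coordinate midpoint of $x_\pm$. So \eqref{eq:mid} gives $m_h^2\le Ch^{-4}\beta(x_-,x_+-x_-)+C$. The change of variables $(x,v)\mapsto(x_-,(x_+-x_-)/h)$ converges smoothly to $(x,2v)$. By Proposition \ref{prop:par}, $m_h$ is therefore bounded in $L^2_{\rm loc}(TX)$. Hence $m_h\to0$ in $L^1_{\rm loc}$.

Let $p\in Y$ and $f=d^2(u,p)$. By \eqref{eq:npc}, locally on $TX$,
\[
f(x_+)+f(x_-)-2f(x)\ge\tfrac12d^2(u(x_-),u(x_+))-Ch^2m_h .
\]
Divide by $h^2$ and let $h\to0$. The second derivative of $f$ along the geodesic flow is at least $2c^2|v|^2$ as a distribution. So $f(\gamma(t))-c^2t^2$ is convex for almost every unit speed geodesic $\gamma$, and by continuity for every one. Take $p=u(\gamma(0))$. This convex function vanishes at $0$, and it is nonpositive because $u$ is $c$-Lipschitz. So it vanishes identically, which is the last assertion.
\end{proof}

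\begin{corollary}
In Theorem \ref{thm:rankone}, suppose that $\Gamma$ is cocompact, that $Y$ is locally compact, and that $\Gamma$ fixes no point of $Y$ or of its boundary at infinity. Then some piece has a tangent subspace on which its curvature tensor is that of a rescaled copy of $X$. If the pieces are totally geodesic, $Y$ contains an invariant convex subset equivariantly homothetic to $X$.
\end{corollary}
\begin{proof}
An equivariant harmonic map exists by \cite[Theorem 2.2.1]{ks2}, and it is not constant. So $\pi=c^2g$ with $c>0$. Then $\calR\pi=0$ and $A=0$, and Theorem \ref{thm:gauss} gives $w^*R^N=c^2R^X$ almost everywhere. The last assertion follows from Theorem \ref{thm:rankone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Let $m=\dim_{\mathbb C}M$, and let $\{Z_\alpha\}$ be a unitary frame of type $(1,0)$. The functional
\[
Q(S)=\sum_{\alpha,\beta}S(Z_\alpha,Z_\beta,\bar Z_\beta,\bar Z_\alpha)
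\]
is parallel and admissible. The tensor $R^M$ vanishes when its first two or its last two arguments have the same type, so $Q(R^M\!\cdot\pi)=0$. For trace-free $A$, \eqref{eq:AA} gives $Q(A\wedge A)=-\sum|A(Z_\alpha,\bar Z_\beta)|^2$. Since $\int_MQ(\calR\pi)=0$, Theorem \ref{thm:bochner} shows that $A(Z_\alpha,\bar Z_\beta)=0$ almost everywhere. By Theorem \ref{thm:gauss} and \eqref{eq:first},
\[
\nabla_{Z_\gamma}\pi(Z_\alpha,\bar Z_\beta)=\langle A(Z_\gamma,Z_\alpha),dw(\bar Z_\beta)\rangle
\]
is symmetric in $\alpha$ and $\gamma$. As $T_u$ is real and lies in $W^{1,1}$, this says that $T_u$ is closed.

Let $\omega'$ be a K\"ahler form cohomologous to $\omega$, and let $u'$ have least energy for $\omega'$. Then $T_{u'}$ is closed too. Up to a dimensional constant, $E_\omega(u)=\int_MT_u\wedge\omega^{m-1}$, and this depends only on the class of $\omega$. Therefore
\[
E_{\omega'}(u)=E_\omega(u)\le E_\omega(u')=E_{\omega'}(u').
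\]
So $u$ is harmonic for $\omega'$.

Finally, let $\omega_1$ be any K\"ahler form near a point $x$. In holomorphic coordinates centered at $x$, write $\omega_1-\omega=\sqrt{-1}\,\partial\bar\partial\varphi$ with $\varphi=O(|z|^2)$. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\chi_\lambda=\chi(\lambda^{-1}\log|z|)$. Then
\[
\omega'=\omega+\sqrt{-1}\,\partial\bar\partial(\chi_\lambda\varphi)=(1-\chi_\lambda)\omega+\chi_\lambda\omega_1+O(1/\lambda).
\]
For large $\lambda$ this is a K\"ahler form on $M$, cohomologous to $\omega$ and equal to $\omega_1$ near $x$. So $u$ is harmonic for $\omega_1$ near $x$.
\end{proof}

\begin{remark}\label{rem:sharp}
The curvature hypothesis is needed even on pieces of lower dimension. Let $\Gamma$ be cocompact, and let $g'$ be a negatively curved $\Gamma$-invariant perturbation of the metric of $X$ that is not locally symmetric. The equivariant harmonic map $X\to(X,g')$ is not a homothety. The warped product $Y=(\RR\times X,\ dt^2+e^{2\lambda|t|}g')$ is NPC \cite{ab}, and it contains $(X,g')$ as the convex subset $t=0$. So the conclusion of Theorem \ref{thm:rankone} fails for $Y$. Yet for large $\lambda$, both open halves of $Y$ have negative curvature operator.
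\end{remark}

\section{Appendix}
A \textbf{Riemannian simplicial complex} carries a smooth metric on each closed simplex, and these metrics agree on common faces. The faces need not be totally geodesic.

\begin{lemma}\label{lem:complex}
Each open simplex $N$ of a locally finite NPC Riemannian simplicial complex is a smooth piece.
\end{lemma}
\begin{proof}
The inequality $d\le d_N$ is clear. Near a point of $N$, write the points of the complex as $(1-\sum_vy_v)s+\sum_vy_vv$. Here $s\in N$, and $v$ runs through the vertices of the link of $N$. Let $b_v(s)$ be the orthogonal projection of $\partial/\partial y_v$ to $T_sN$. It is determined by the metric on the simplex spanned by $N$ and $v$. So
\[
\rho(s,y)=s+\sum_vy_vb_v(s)
\]
is a well defined local retraction to $N$, smooth on each simplex. Along $N$ its differential is the orthogonal projection to $TN$. Hence every Lipschitz curve $\gamma=(s,y)$ near the given point satisfies
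\[
|\gamma'|^2\ge(1-C|y|)\,|(\rho\circ\gamma)'|^2+c\,|y'|^2
\]
for some constants $C,c>0$. Let $\gamma:[0,1]\to Y$ be the geodesic, of length $\ell$, between nearby points $p,q\in N$. Then $|(\rho\circ\gamma)'|\le C\ell$ and $y(0)=0$. Integrating, we get
\[
\ell^2\ge d_N^2(p,q)-C\ell^2\max|y|+c\max|y|^2\ge d_N^2(p,q)-C\ell^4 .
\]
This gives \eqref{eq:piece}.
\end{proof}

\end{document}
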